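\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmmain}{Theorem \ref{thm:main}}
\newtheorem*{thmrat}{Theorem \ref{thm:rational}}
\newtheorem*{corfake}{Corollary \ref{cor:fake}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
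\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dv}{div}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\setlist[enumerate]{label=\textit{\roman*}\textup{)}}

\title[Washington's theorem for CM fields]{Eisenstein torsion on Shimura curves and Washington's theorem for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11R23, 11R29; Secondary 11G18, 11R37}
\keywords{Iwasawa theory, class groups, anticyclotomic extensions, Shimura curves, Euler systems}

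\begin{document}

\begin{abstract}
We construct a substitute modulo $\ell$ for elliptic units over an arbitrary CM field $F$. It is obtained by evaluating at CM points a $\mu_\ell$-torsor of a Shimura curve, attached to a rational torsion point of its Jacobian.

As an application, we prove the analogue of Washington's theorem for the anticyclotomic $\ZZ_p$-extension of $F$ attached to a degree one prime of its real subfield $k$: the $\ell$-class groups stabilise along the tower for every odd prime $\ell\neq p$ unramified in $k$. The same follows for the corresponding fake $\ZZ_p$-extension of $k$. Nothing is assumed on the degree or the class number of $F$, nor on the splitting of $p$ and $\ell$ in $F/k$.
\end{abstract}
\maketitle

\section{Introduction}

This paper studies the part prime to $p$ of class numbers along $\ZZ_p$-extensions. Fix two distinct primes $p$ and $\ell$, and write $A_L$ for the $\ell$-Sylow subgroup of the class group of a number field $L$. Iwasawa's formula describes the $p$-part of the class numbers of the layers $L_n$ of any $\ZZ_p$-extension $L_\infty/F$. Caputo and Nuccio~\cite{CN} prove a formula of the same shape in the non-normal towers that they call fake $\ZZ_p$-extensions of dihedral type. These formul\ae{} say nothing about the rest of the class number, for which no structure theory is available. The model result is the following.

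\begin{theorem*}[Washington \cite{Was78}]
If $F/\QQ$ is abelian and $L_\infty/F$ is the cyclotomic $\ZZ_p$-extension, then $|A_{L_n}|$ is bounded.
\end{theorem*}

Analogues are known over imaginary quadratic fields of class number one, for primes $p,\ell\geq5$ that both split. They are due to Lamplugh~\cite{Lam15} for the extension ramified at a single prime, and to Kundu and Lei~\cite{KL} for the anticyclotomic extension. Both proofs show that certain $L$-values are $\ell$-adic units and then pass to class groups through elliptic units. Over a CM field of higher degree there are results on $L$-values, by Hida~\cite{Hid04} and by Burungale, He, Tian and Ye~\cite{BHTY}, when all primes above $\ell$ split over the real subfield. But elliptic units are missing, and we are not aware of any earlier boundedness theorem for class groups in the anticyclotomic towers of such fields.

To state our result, let $k$ be a totally real field of degree $d$ and let $F/k$ be a totally imaginary quadratic extension. Write $\Ad$ for the finite ad\`eles of $k$. For an ideal $\mathfrak c$ of $\OO_k$, let $F[\mathfrak c]$ be the ring class field defined by
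\[
\Gal(F[\mathfrak c]/F)=(F\otimes_k\Ad)^\times\big/F^\times\,\Ad^\times\,\widehat{\OO}_{\mathfrak c}^{\times},\qquad \OO_{\mathfrak c}=\OO_k+\mathfrak c\,\OO_F .
\]
Let $\fp$ be a prime of $k$ with $k_\fp=\QQ_p$. Our only assumption on $\ell\neq p$ is
\begin{equation}\label{H}\tag{H}
\text{no completion of $k$ at a prime above $\ell$ contains $\mu_\ell$.}
\end{equation}
It forces $\ell$ to be odd. It holds if $\ell$ is odd and unramified in $k$, and it holds for every $\ell>d+1$.

\begin{thmmain}
Assume \eqref{H}. Let $\ff$ be an ideal of $\OO_k$ prime to $\ell\fp$, all of whose prime divisors split in $F$. Then extension of ideals is an isomorphism
\[
A_{F[\ff\fp^{n-1}]}\xrightarrow{\ \sim\ }A_{F[\ff\fp^{n}]}\qquad\text{for all }n\gg0 .
\]
\end{thmmain}

The prime $\fp$ and the primes above $\ell$ may be split, inert or ramified in $F$, and $\ell$ may divide $[F[\ff\fp^n]:F]$. The field $F[\fp^\infty]$ contains a unique $\ZZ_p$-extension $L_\infty/F$, which is pro-dihedral over $k$. For odd $p$, the subfield $K_\infty=\bigcup K_n$ fixed by an involution is a fake $\ZZ_p$-extension of $k$ in the sense of~\cite{CN}. We obtain the complement of the formula proved there.

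\begin{corfake}
Assume \eqref{H}. Then $|A_{L_n}|$ and $|A_{K_n}|$ are constant for $n\gg0$.
\end{corfake}

When the primes above $\ell$ split in $F/k$, Corollary~\ref{cor:iwasawa} shows that the $\ell$-adic cyclotomic Iwasawa modules of the layers stabilise too.

The proof uses no $L$-function. To explain it, recall that modulo $\ell$-th powers a modular unit whose divisor is divisible by $\ell$ is a $\mu_\ell$-torsor of the modular curve, that is, a rational $\ell$-torsion point of the Jacobian. A Shimura curve $Y$ over $k\neq\QQ$ has no cusps and no units, but it may still have such torsors.

\begin{thmrat}
Assume \eqref{H}. The Jacobian of the Shimura curve $Y$ of \S\ref{ss:setup} has a $k$-rational point of order $\ell$ whose associated covering is not a congruence covering.
\end{thmrat}

A topological argument (Proposition~\ref{prop:u}) produces an Eisenstein point $u$ of order $\ell$, but only shows that it generates either $\ZZ/\ell$ or $\mu_\ell$. We treat both possibilities together. Evaluating the covering attached to $u$ at CM points gives an Euler system modulo $\ell$. Its reduction at a suitable inert prime is a non-trivial function on a definite quaternion algebra (Proposition~\ref{prop:good}), and equidistribution then shows that almost all of its $\chi$-components are non-zero (Proposition~\ref{prop:toric}). This forces a Selmer group to vanish (Theorem~\ref{thm:selmer}). If $u$ generated $\mu_\ell$, that Selmer group would contain the global units, against Dirichlet's theorem. Hence $u$ is rational, and then the Selmer group is dual to the class group.

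Several steps adapt earlier ideas. The trace argument in Proposition~\ref{prop:toric} goes back to Washington, and its combination with Ratner's theorem is due to Vatsal~\cite{Vat03}; we use the equidistribution theorem of Cornut and Vatsal~\cite{CV}, in a way close to~\cite{BHTY}. The link between supersingular points and $S$-arithmetic groups is Ihara's~\cite{Iha75}, and Cornut~\cite{Cor02} applied it to Heegner points. The derived classes are modelled on those of Thaine~\cite{Tha88} and Kolyvagin~\cite{Kol90}. Closest in spirit is Vatsal's determination of the multiplicative subgroups of $J_0(N)$ in~\cite{Vat05}, which takes non-vanishing theorems in anticyclotomic towers as an input; here such a theorem is the output. We do not treat primes $\fp$ of higher degree, nor the finitely many $\ell$ excluded by~\eqref{H}: see Remark~\ref{rmk:limits}.

\section{Preliminaries on toric sums}

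\subsection{Ring class characters: notation and generalities}\label{ss:characters}
From now on $k,F,\fp,\ell,\ff$ are as in Theorem~\ref{thm:main}, and \eqref{H} is in force. Set $E=\overline{\FF}_\ell$. We write $\omega$ for the cyclotomic character modulo $\ell$ and $\varepsilon$ for the quadratic character of $F/k$. For a prime $w$ of $k$, we denote by $Nw$ its norm and by $\Ad^w$ the finite ad\`eles away from $w$. Fix a non-empty finite set $S$ of primes of $k$, split in $F$ and prime to $\ell\fp$, which contains the divisors of $\ff$.

Let $T$ be the $k$-torus $F^\times/k^\times$ and let $T_w^0\subseteq T(k_w)$ be the image of $\OO_{F,w}^\times$. This is the maximal compact subgroup of $T(k_w)$, unless $w$ ramifies in $F$. In that case $T(k_w)=T_w^0\sqcup\pi_wT_w^0$, where $\pi_w$ is a uniformiser of $F_w$. Let $T^c$ be the product over all $w\neq\fp$ of the maximal compact subgroups, and let $V_n\subseteq T(k_\fp)$ be the image of $(\ZZ_p+p^n\OO_{F,\fp})^\times$.

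By a \emph{character} we mean a finite order character $\chi\colon\Gal(F[\ff\fp^\infty]/F)\to E^\times$, also viewed on $T(k)\backslash T(\Ad)$. Its \emph{level} is the least $n$ with $\chi(V_n)=1$, and its \emph{type} is $\theta=\chi|_{T^c}$. There are finitely many types, and finitely many characters of each level. Given a type $\theta$, put
\[
T_\theta=\prod_{w\in S}\ker\bigl(\theta|_{T_w^0}\bigr)\times\prod_{w\notin S\cup\{\fp\}}T_w^0,\qquad \Phi=T^c/T_\theta,\qquad \GG=T(k)\backslash T(\Ad)/T_\theta .
\]
The group $\Phi$ is finite of order prime to $\ell$. Let $R_n/F$ be the abelian extension with group $\GG_n=\GG/V_n$. It is normal over $k$, and complex conjugation acts on $\GG_n$ by inversion.

\begin{lemma}\label{lem:G}\leavevmode
\begin{enumerate}
\item We have $\GG=G_0\times\Gamma$ with $G_0$ finite and $\Gamma\cong\ZZ_p$. For $n\gg0$, the intersection $T(k)\cap T^cV_n$ is trivial, $V_n\subseteq\Gamma$ and $V_{n+1}=V_n^p$.
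\item The group $\Phi$ injects into $G_0$. It contains every element of $G_0$ which has a representative $t$ with $t_\fp\in T(k)$.
\item The decomposition groups in $\GG$ of $\fp$ and of the primes split in $F$ are infinite. For almost all $\chi$, the groups $H^1(F_{\mathfrak w},\chi^{-1})$ and $H^1(F_{\mathfrak w},\omega\chi^{-1})$ vanish at every prime $\mathfrak w$ above $S\cup\{\fp\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $T(k)$ is discrete and cocompact in $T(\Ad)$, because $\OO_k^\times$ has finite index in $\OO_F^\times$. For $n\gg0$ we have $V_n\cong\ZZ_p$ and $V_{n+1}=V_n^p$. The finite group $T(k)\cap T^cV_n$ embeds into $V_n$, so it is trivial, and $V_n$ is an open subgroup of $\GG$. This gives \textit{i}).

Let $t\in T(\Ad)$ have $t_\fp=1$, and suppose that $t^m\in T(k)T_\theta$. Looking at $\fp$ shows that $t^m\in T_\theta$, so $t\in T^c$. This proves \textit{ii}). It also shows that a uniformiser at a split prime $w\neq\fp$ has infinite order in $\GG$, while the decomposition group at $\fp$ contains $V_n$. Thus the order of $\chi$ on these groups tends to infinity with its level. Finally, for $\mathfrak w\nmid\ell$ a character other than $1$ and $\omega$ has trivial $H^1$, by local duality and the Euler characteristic formula.
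\end{proof}

\subsection{Local test vectors}
Let $N\subseteq\PGL_2$ be the group of the matrices $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:local}
Let $V$ be a smooth $E$-representation of $\PGL_2(k_w)$ with no non-zero vector fixed by $\SL_2(k_w)$. Let $\varphi\in V$ be non-zero and fixed by a compact open subgroup $U_w$.
\begin{enumerate}
\item Suppose that $w\nmid\ell$, and let $\theta$ be a smooth character of $A=\operatorname{diag}(\OO_w^\times,1)$. There exists $\xi\in\ZZ[\PGL_2(k_w)/U_w]$, invariant under $\ker\theta$ and with average zero over some $N(w^{-r}\OO_w)$, such that $\sum_{h\in A/\ker\theta}\theta(h)\,h\,\xi\varphi\neq0$.
\item Suppose that $U_w=\PGL_2(\OO_w)$, and that $\pi$ moves the vertex of the tree fixed by $U_w$ to a neighbour. Then $\varphi+a\pi\varphi\neq0$ for all $a\in E^\times$.
\item Suppose that $k_w=\QQ_p$ and $U_w=\PGL_2(\ZZ_p)$. If $\zeta\in E^\times$ has order $p^r>1$, then $\sum_{a\bmod p^r}\zeta^a\,\mathbf n(a/p^r)\varphi\neq0$.
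\end{enumerate}
\end{lemma}

\begin{proof}
\textit{i}) A smooth vector fixed by $N(k_w)$ is fixed by $\SL_2(k_w)$. Hence there is a non-trivial character $\eta$ of some $N_r=N(w^{-r}\OO_w)$ whose projector satisfies $e_\eta\varphi\neq0$. We may increase $r$, replacing $\eta$ by a suitable extension. In doing so the stabiliser $A_\eta$ of $\eta$ in $A$ shrinks to $1$, so we may assume that $A_\eta\subseteq U_w\cap\ker\theta$. The vectors $te_\eta\varphi$, for $t\in A/A_\eta$, lie in distinct eigenspaces of $N_r$. Therefore
\[
\xi'=\sum_{t\in\ker\theta/A_\eta}t\,e_\eta[U_w]\in E[\PGL_2(k_w)/U_w]
\]
has all the required properties except integrality. Let $e_1$ be the average over $N_r$. Since $\xi'=(1-e_1)\xi'$, it is an $E$-combination of the elements $(1-e_1)o$, where $o$ is the sum of an orbit of $\ker\theta$. One of these, multiplied by a power of $Nw$, is the desired $\xi$.

\textit{ii}) Otherwise $\varphi$ is fixed by $\SL_2(\OO_w)$ and by $\pi\SL_2(\OO_w)\pi^{-1}$, which generate $\SL_2(k_w)$.

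\textit{iii}) If the sum vanishes for one $\zeta$ of order $p^r$, then it vanishes for all of them, as we see by applying diagonal matrices of $U_w$. Thus $\varphi$ has no component along the faithful characters of $N(p^{-r}\ZZ_p)/N(\ZZ_p)$, so it is fixed by $\mathbf n(1/p)$. This matrix and $\SL_2(\ZZ_p)$ generate $\SL_2(\QQ_p)$.
\end{proof}

\subsection{Non-vanishing of toric sums}\label{ss:toric}
Let $B'$ be a totally definite quaternion algebra over $k$ containing $F$. Suppose that it is split at all finite primes outside a finite set $R'$ of primes which are inert in $F$ and prime to $\ell\fp$. Let $G'=B'^\times/k^\times$, and let $G'^1\subseteq G'(\Ad)$ be the image of the elements of reduced norm one.

For $w\notin R'$ we identify $B'_w$ with $M_2(k_w)$ in such a way that $\OO_{F,w}\subseteq M_2(\OO_w)$, and that $T$ is diagonal if $w\in S$. At $\fp$ we write $\OO_{F,\fp}=\ZZ_p\vartheta\oplus\ZZ_p$ and use the regular representation in the basis $(\vartheta,1)$. Put $g_n=\operatorname{diag}(p^n,1)\in G'(k_\fp)$. Then $g_n^{-1}V_ng_n\subseteq\PGL_2(\ZZ_p)$. For fixed $r$ and $n\gg0$, the map $a\mapsto1+ap^{n-r}\vartheta$ identifies $\ZZ/p^r$ with $V_{n-r}/V_n$, and a computation in the basis $(p^n\vartheta,1)$ gives
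\begin{equation}\label{eq:unipotent}
(1+ap^{n-r}\vartheta)\,g_n\in g_n\,\mathbf n(a/p^r)\,\PGL_2(\ZZ_p).
\end{equation}

Let $\cA$ be the space of locally constant functions $G'(k)\backslash G'(\Ad)\to E$, with the action of $G'(\Ad)$ by right translation. Let $\cN\subseteq\cA$ be the subspace fixed by $G'^1$. We write $\HH_w$ for the standard Hecke operator at $w$.

\begin{lemma}\label{lem:noinv}
For $w\notin R'$, no non-zero vector of $\cA/\cN$ is fixed by $\SL_2(k_w)$.
\end{lemma}

\begin{proof}
If the class of $\varphi$ is fixed, then $g\mapsto g\varphi-\varphi$ is a homomorphism from the perfect group $\SL_2(k_w)$ to $\cN$. So $\varphi$ itself is fixed, and $\varphi\in\cN$ by strong approximation.
\end{proof}

The next statement is the totally definite case of \cite[Corollary~2.10]{CV}.

\begin{theorem}[Cornut--Vatsal]\label{thm:CV}
Let $U'\subseteq G'(\Ad)$ be a compact open subgroup, and let $t_1,\dots,t_m\in T(\Ad)$ have $\fp$-components which are pairwise distinct modulo $T(k)$. For $n\gg0$ the following holds: given $t_0\in T(\Ad)$ and $y_1,\dots,y_m\in G'^1$, there exists $t\in T(\Ad)$ such that
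\[
t\,t_i\,g_n\in G'(k)\,t_0\,t_i\,g_n\,y_i\,U'\qquad\text{for }1\leq i\leq m .
\]
\end{theorem}

\begin{definition}\label{def:adm}
Fix a type $\theta$. A function $\psi\in\cA$ is \emph{admissible} if
\begin{enumerate}
\item it is fixed by $T_\theta$;
\item for $w\notin S\cup R'$, it is fixed by $\PGL_2(\OO_w)$ and $\HH_w\psi=(1+Nw)\psi$;
\item its average over $N(w^{-r}\OO_w)$ is zero, for some $w\in S$ and some $r$.
\end{enumerate}
For such a function and for $\chi$ of type $\theta$ and level $n$, we set
\[
\psi^\theta=\sum_{h\in\Phi}\theta(h)\,h\psi\qquad\text{and}\qquad\Theta(\psi,\chi)=\sum_{t\in\GG_n}\chi(t)\,\psi(tg_n).
\]
\end{definition}

\begin{proposition}\label{prop:toric}
If $\psi$ is admissible and $\psi^\theta\neq0$, then $\Theta(\psi,\chi)\neq0$ for all but finitely many $\chi$ of type $\theta$.
\end{proposition}

\begin{proof}
Let $E_0\subseteq E$ be a finite field containing $\mu_{2p}$, the values of $\psi^\theta$ and those of all characters of $G_0$. Let $p^r$ be the $p$-part of $|E_0^\times|$. For $\zeta$ of order $p^r$, put
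\[
\Psi_\zeta=\sum_{a\bmod p^r}\zeta^a\,\mathbf n(a/p^r)\,\psi^\theta ,
\]
where the matrices are taken at $\fp$. Both $\psi^\theta$ and $\Psi_\zeta$ inherit property \textit{iii}) of Definition~\ref{def:adm}, so they vanish on every coset of $G'^1$ on which they are constant. In particular $\psi^\theta\notin\cN$, and $\Psi_\zeta\neq0$ by Lemma~\ref{lem:noinv} and Lemma~\ref{lem:local}-\textit{iii}).

We claim that $\Psi_\zeta$ is non-zero on both fibres of $\varepsilon\circ\Nrd\colon G'(\Ad)\to\{\pm1\}$. There is a prime $w\notin S\cup R'\cup\{\fp\}$ which does not split in $F$ and satisfies $Nw\not\equiv-1\pmod\ell$. Indeed, if $\omega\neq\varepsilon$ this follows from Chebotarev's theorem, and if $\omega=\varepsilon$ any $w\mid\ell$ will do, by~\eqref{H}. If $w$ is inert, then $\HH_w$ exchanges the two fibres and acts on $\Psi_\zeta$ by a non-zero scalar. If $w$ is ramified, then $\Psi_\zeta$ is fixed by an Iwahori subgroup at $w$, on which $\varepsilon\circ\Nrd$ is non-trivial. The claim follows in both cases.

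Suppose now that $\Theta(\psi,\chi)=0$, with $\chi$ of large level $n$. Then $\sum_{t\in\GG_n}\chi(t)\psi^\theta(t_0tg_n)=0$ for all $t_0\in T(\Ad)$. By Lemma~\ref{lem:G}-\textit{i}), $\chi$ is faithful on $\Gamma/V_n$, so $\chi(t)\in E_0$ if and only if $t\in G_0\times V_{n-r}/V_n$. The extension $E_0(\chi)/E_0$ has $p$-power degree, and its trace kills the values $\chi(t)\notin E_0$. Let $t_1=1,t_2,\dots,t_m$ represent $G_0/\Phi$, and put $\zeta=\chi(1+p^{n-r}\vartheta)$. Taking the trace, using~\eqref{eq:unipotent} and dividing by $|\Phi|$, we find
\[
\sum_{i=1}^m\chi(t_i)\,\Psi_\zeta(t_0t_ig_n)=0\qquad\text{for all }t_0\in T(\Ad).
\]
By Lemma~\ref{lem:G}-\textit{ii}), Theorem~\ref{thm:CV} applies to the $t_i$, with $U'$ fixing the finitely many functions $\Psi_\zeta$. For $n\gg0$ it yields $\sum_i\chi(t_i)\Psi_\zeta(t_0t_ig_ny_i)=0$ for all $t_0$ and all $y_i\in G'^1$. Letting only $y_1$ vary, we see that $\Psi_\zeta$ is constant, hence zero, on every coset $t_0g_nG'^1$. But $G'(k)T(\Ad)g_nG'^1$ is a whole fibre of $\varepsilon\circ\Nrd$, by class field theory and the Hasse--Schilling theorem. This contradicts the claim.
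\end{proof}

\section{The Euler system of an Eisenstein torsion point}

\subsection{Arithmetic set-up}\label{ss:setup}
If $d$ is odd, let $R=\emptyset$. If $d$ is even, let $R=\{v\}$, where $v\nmid\ell\fp$ is a prime inert in $F$. Let $B$ be a quaternion algebra over $k$ ramified exactly at $R$ and at all real places but one. Fix an embedding $F\subseteq B$, put $G=B^\times/k^\times$, and for $w\notin R$ identify $B_w$ with $M_2(k_w)$ as in \S\ref{ss:toric}.

Choose two distinct primes $\fq,\fq'\nmid\ell\fp$ split in $F$, with $N\fq>9$ and $N\fq\equiv1\pmod\ell$. We take for $S$ the set formed by $\fq$, $\fq'$ and the divisors of $\ff$. Define $U=\prod U_w\subseteq G(\Ad)$ as follows: $U_\fq$ is the principal congruence subgroup of level $\fq$, $U_{\fq'}$ is a torsion-free principal congruence subgroup, $U_v$ is the image of $\OO_{B_v}^\times$, and $U_w=\PGL_2(\OO_w)$ otherwise. Primes outside $R\cup\{\fq,\fq'\}$ will be called \emph{good}.

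Let $Y/k$ be the canonical model of the Shimura curve
\[
Y(\CC)=G(k)\backslash(\CC\smallsetminus\RR)\times G(\Ad)/U ,
\]
with cusps added if $k=\QQ$. It is smooth and projective, but it need not be geometrically connected. A divisor has \emph{degree zero} if it has degree zero on each geometric component, and $J=\Pic^0_{Y/k}$. Let $z_0$ be a fixed point of $F^\times$, and put $P(g)=[z_0,g]$ for $g\in G(\Ad)$. Finally, let
\[
\Sigma=\{\lambda\notin R\cup\{\fp\}\ :\ \lambda\text{ is inert in }F\text{ and }N\lambda\equiv-1\bmod\ell\}.
\]

We use the following standard facts; see \cite{Car86}, \cite[\S3]{CV}, \cite[\S\S1--2]{Nek07} and \cite[\S1]{Nek12}. The last one is the \v Cerednik--Drinfeld uniformisation.
\begin{enumerate}[label=(Y\arabic*)]
\item\label{Y1} The points $P(g)$ are defined over abelian extensions of $F$. With a suitable normalisation of the Artin map, $t\in T(\Ad)$ sends $P(g)$ to $P(tg)$.
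\item\label{Y2} At a good prime $w$, the curve $Y$ has good reduction. The correspondence $\HH_w$ is its own transpose, and it reduces to $\Fr_*+\Fr^*$, where $\Fr$ is the Frobenius endomorphism of the special fibre. More precisely, the curve $Y_0(w)$ of Iwahori level at $w$ has a model whose special fibre consists of two copies of that of $Y$, each supersingular point $x$ of the first copy being glued transversally to the point $\Fr\,x$ of the second. The two projections to $Y$ are $(\mathrm{id},\Fr)$ and $(\Fr,\mathrm{id})$.
\item\label{Y3} For $\lambda\in\Sigma$ there are a totally definite algebra $B'\supseteq F$, an isomorphism $B\otimes\Ad^\lambda\cong B'\otimes\Ad^\lambda$ which is the identity on $F$, and a compact open subgroup $U'_\lambda\supseteq T(k_\lambda)$ with the following properties. The supersingular points are rational over $\FF_{N\lambda^2}$ and are indexed by $G'(k)\backslash G'(\Ad)/U^\lambda U'_\lambda$. Those on a given geometric component form the image of a coset of $G'^1$. For $g\in G(\Ad^\lambda)$, the point $P(g)$ reduces to the class of $g$.
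\item\label{Y4} If $R=\{v\}$, then $Y$ has a regular semistable model over the maximal unramified extension of $\OO_v$. There are $B'\supseteq F$, an isomorphism away from $v$ and a subgroup $U'_v$ as in \ref{Y3} such that, for $g\in G(\Ad^v)$, the irreducible component of the special fibre met by $P(g)$ depends only on the class of $g$ in $G'(k)\backslash G'(\Ad)/U^vU'_v$.
\end{enumerate}
In \ref{Y3} and \ref{Y4}, a prime of $\bar k$ above $\lambda$ or $v$ has been fixed. The algebra $B'$ attached to $w\in\Sigma\cup R$ is as in \S\ref{ss:toric}, with $R'=R\cup\{w\}$. We write $\cA_w$ and $\cN_w$ for its spaces of functions.

\subsection{An Eisenstein torsion point}
The group $Q=\mathrm{PSL}_2(\OO_k/\fq)$ acts on $Y$ over $k$ and preserves each geometric component. Let $N_0\subseteq Q$ be the upper unipotent subgroup.

\begin{proposition}\label{prop:u}
There exists a point $u\in J(\bar k)$ of order $\ell$ such that
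\begin{enumerate}
\item $\HH_wu=(1+Nw)u$ for every good prime $w$;
\item $\sum_{\nu\in N_0}\nu u=0$;
\item $\FF_\ell u$ is stable under $\Gal(\bar k/k)$, and is isomorphic to $\ZZ/\ell$ or to $\mu_\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathfrak m$ be the ideal generated by $\ell$ and the operators $\HH_w-1-Nw$ for good $w$. Since $U_{\fq'}$ is torsion-free, $Q$ acts freely on $Y(\CC)$ away from the cusps, whose stabilisers have order prime to $\ell$. We thus have a Hecke equivariant spectral sequence
\[
H^i\bigl(Q,H^j(Y(\CC),\FF_\ell)_{\mathfrak m}\bigr)\Longrightarrow H^{i+j}(Y(\CC)/Q,\FF_\ell)_{\mathfrak m}.
\]
The group $Q$ is simple and its Schur multiplier has order at most $2$, so $H^1(Q,\FF_\ell)=H^2(Q,\FF_\ell)=0$. If $Q$ acted trivially on $H^1(Y(\CC),\FF_\ell)_{\mathfrak m}$, then $H^2(Y(\CC)/Q,\FF_\ell)_{\mathfrak m}$ would inject into $H^2(Y(\CC),\FF_\ell)$. But this map is zero, because $\ell$ divides $|Q|$. Its source is non-zero, because $\mathfrak m$ kills the sum of the fundamental classes of the components.

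Hence $Q$, and so $N_0$, acts non-trivially on $J[\ell]_{\mathfrak m}$. As $\ell\nmid|N_0|$, the subspace $W\subseteq J[\ell]$ defined by \textit{i}) and \textit{ii}) is a non-zero Galois module. We conclude as in \cite[\S II.14]{Maz77}. By \ref{Y2} and Chebotarev's theorem, $(g-1)(g-\omega(g))$ kills $W$ for every $g\in\Gal(\bar k/k)$. So $W\oplus\Hom(W,\mu_\ell)$ has the same characteristic polynomials as $(1\oplus\omega)^{\dim W}$. By the Brauer--Nesbitt theorem, a simple submodule of $W$ is $\ZZ/\ell$ or $\mu_\ell$.
\end{proof}

Fix such a point $u$, and put $M^*=\FF_\ell u$ and $M=\Hom(M^*,\mu_\ell)$. One of these modules is $\ZZ/\ell$ and the other is $\mu_\ell$. For a divisor $D$ of degree zero on $Y$, rational over an extension $L/k$, let
\[
c(D)\in H^1(L,M)
\]
be the image of its Kummer class under the map $J[\ell]\to M$ given by the Weil pairing. The map $c$ is additive and Galois equivariant, and
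\begin{equation}\label{eq:hecke}
c(\HH_wD)=(1+Nw)\,c(D)\qquad\text{for every good }w .
\end{equation}

It can be computed with a function. Let $k'=k(\mu_\ell)$. The obstruction to representing $u$ by a $k'$-rational divisor lies in the $\ell$-torsion of the Brauer group of $H^0(Y_{k'},\OO_Y)$, on which $N_0$ acts trivially. It vanishes by Proposition~\ref{prop:u}-\textit{ii}). So $u$ is the class of a divisor $Z$ on $Y_{k'}$, and $\ell Z=\dv f$ for a function $f$ on $Y_{k'}$. Over $L\supseteq k'$ the point $u$ identifies $M$ with $\mu_\ell$. With the appropriate sign in the Weil pairing we then have (see~\cite{Sch98})
\begin{equation}\label{eq:fD}
c(D)=f(D)\in L^\times/(L^\times)^\ell
\end{equation}
whenever $D$ and $Z$ are disjoint. Locally constant factors of $f$ do not affect $f(D)$. We may move $Z$ away from any finite set of points. Given $\lambda\in\Sigma$, we may also arrange that its reductions above $\lambda$ avoid the supersingular points, and we always do so when working at $\lambda$.

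\subsection{Local behaviour}
Over a local field, call a class in $H^1(-,\ZZ/\ell)$ \emph{finite} if it is unramified, and a class in $H^1(-,\mu_\ell)$ \emph{finite} if it is represented by a unit. We apply this to $M$ and $M^*$ according to their structure as $\Gal(\bar k/k)$-modules. Finite classes for $M$ are orthogonal to finite classes for $M^*$ under local duality. Moreover, a class is finite as soon as it becomes so in an unramified extension.

\begin{lemma}\label{lem:finite}
The class $c(D)$ is finite at every prime above a good prime $w$.
\end{lemma}

\begin{proof}
Let $\mathcal J/\OO_w$ be the abelian scheme extending $J$, and let $\cC\subseteq\mathcal J[\ell]$ be the closure of $M^*$. Locally the Kummer class of $D$ extends to a flat $\mathcal J[\ell]$-torsor, so $c(D)$ extends to a torsor under the Cartier dual $\cC^\vee$. This suffices if $w\nmid\ell$.

Let $w\mid\ell$. If $M^*=\ZZ/\ell$, then $u$ defines a morphism $\ZZ/\ell\to\cC$. Its dual $\cC^\vee\to\mu_\ell$ shows that $c(D)$ is the class of a unit. If $M^*=\mu_\ell$, we must show that $\cC^\vee$ is \'etale. The operator $\HH_w$ is the identity of $\cC$. By \ref{Y2}, on the special fibre it is the sum of Frobenius and Verschiebung. So the special fibre of $\cC$ is not of local-local type. If it were \'etale, Verschiebung would vanish on it and Frobenius would be the identity, whence $\mu_\ell\subseteq k_w$, against~\eqref{H}. Therefore $\cC$ is multiplicative.
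\end{proof}

At the fixed prime of $\bar k$ above $w\in\Sigma\cup R$ we define an invariant $\loc_w$ with values in $\FF_\ell$. For $w=\lambda$, it is the value of an unramified class at the Frobenius of $F_\lambda$, computed in a fixed basis of $M$. For $w=v$, it is the valuation modulo $\ell$ of the class over the maximal unramified extension of $k_v$, where $M=\mu_\ell$.

\begin{lemma}\label{lem:phi}
Let $w\in\Sigma\cup R$. There exists $\varphi_w\in\cA_w$, fixed by $U^wU'_w$, such that
\[
\loc_w c(D)=\sum_ia_i\,\varphi_w(g_i)
\]
for every divisor $D=\sum a_iP(g_i)$ of degree zero with $g_i\in G(\Ad^w)$.
\end{lemma}

\begin{proof}
For $w=\lambda$, scale $f$ on each component so that it has a non-zero reduction $\bar f$. By \ref{Y3} and~\eqref{eq:fD}, we can take for $\varphi_\lambda$ the function $x\mapsto\bar f(x)^{(N\lambda^2-1)/\ell}$ on supersingular points. For $w=v$, the horizontal part of the divisor of $f$ on the regular model is $\ell$ times a Cartier divisor. So the valuation of $f(P(g))$ is congruent modulo $\ell$ to the order of $f$ along the component met by $P(g)$, and we apply \ref{Y4}.
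\end{proof}

\subsection{Non-triviality}
Let $B^1$ be the group of elements of $B$ of reduced norm one. Up to finitely many primes, $\Sigma$ is the set of primes whose Frobenius in $F(\mu_\ell)/k$ is complex conjugation, and $B$ is split at $\Sigma$. By the theorem of Prasad and Rapinchuk on generalised arithmetic progressions~\cite{PR}, the congruence kernel of $B^1$ relative to $\Sigma$ and the infinite places is trivial. In other words,
\begin{equation}\label{CSP}\tag{CSP}
\text{every $\Sigma$-arithmetic subgroup of $B^1$ contains a congruence subgroup.}
\end{equation}

\begin{proposition}\label{prop:good}
The covering attached to $u$ is not a congruence covering, and there exists $\lambda\in\Sigma$ such that $\varphi_\lambda\notin\cN_\lambda$.
\end{proposition}

\begin{proof}
Choose a geometric component $Y^0$ on which $u\neq0$, containing $P(g_0)$ say. Let $\mathbf U=\prod\mathbf U_w\subseteq B^1(\Ad)$ be the preimage of $g_0Ug_0^{-1}$, and let $\Delta=B^1\cap\mathbf U$. The image of $\Delta$ in the Fuchsian group uniformising $Y^0$ is normal, with quotient killed by $2$. So $u$ defines a non-zero homomorphism $\rho\colon\Delta\to\FF_\ell$.

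If $\rho$ vanished on a congruence subgroup, it would extend to $\mathbf U$ and be trivial on $\mathbf U_\fq$, whose order is prime to $\ell$. By strong approximation, each element of $N_0$ acts on $Y^0$ through some $\gamma\in B^1$ with $\gamma\in\mathbf U_w$ for all $w\neq\fq$. So $N_0$ would fix $\rho$, against Proposition~\ref{prop:u}-\textit{ii}). This proves the first assertion.

For $I\subseteq\Sigma$, let $\mathbf U_I$ be the group generated by $\mathbf U$ and the groups $\SL_2(k_\lambda)$ with $\lambda\in I$. Put $\Delta_I=B^1\cap\mathbf U_I$.

\emph{Step 1: if $\varphi_\lambda\in\cN_\lambda$, then $\rho$ extends to $\Delta_{\{\lambda\}}$.} We work on the special fibre over $\FF_{N\lambda^2}$, and put $Y^1=\Fr(Y^0)$. Let $\cU$ be the \'etale $\mu_\ell$-torsor on $Y^0$ obtained by extracting an $\ell$th root of $\bar f$. By assumption and \ref{Y3}, we can multiply $\bar f$ by a constant so that $\cU$ splits at all supersingular points of $Y^0$. Put $\cU'=\Fr^*\cU$ on $Y^1$.

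Consider the connected component $Y^0\cup Y^1$ of the special fibre of $Y_0(\lambda)$. By \ref{Y2}, the pull-back of $\cU$ by the first projection is $(\cU,\Fr^*\cU)$, and the pull-back of $\cU'$ by the second is $((\Fr^2)^*\cU,\Fr^*\cU)$. The Frobenius of $\cU$ gives an isomorphism $\cU\cong(\Fr^2)^*\cU$, which is the identity on split fibres. It therefore glues with the identity on $Y^1$, and the two pull-backs are isomorphic.

Finite \'etale coverings of a proper scheme over a henselian local ring are determined by their special fibres, so the same holds in characteristic zero. Thus $\rho$ agrees on $\Delta\cap\Delta'$ with a homomorphism $\Delta'\to\FF_\ell$, where $\Delta$ and $\Delta'$ are the stabilisers in $\Delta_{\{\lambda\}}$ of two adjacent vertices of the tree at $\lambda$. Since $\Delta_{\{\lambda\}}$ is dense in $\SL_2(k_\lambda)$, it is the amalgam $\Delta*_{\Delta\cap\Delta'}\Delta'$ (see \cite[\S II.1.4]{Ser80}). Hence $\rho$ extends to a homomorphism $\rho_\lambda$ on $\Delta_{\{\lambda\}}$.

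\emph{Step 2: $\rho$ cannot extend to $\Delta_{\{\lambda\}}$ for all $\lambda\in\Sigma$.} Suppose that it does. Let $\widehat\Delta_I$ be the completion of $\Delta_I$ with respect to the subgroups of finite index of $\Delta$. There are exact sequences
\[
1\longrightarrow C\longrightarrow\widehat\Delta_I\longrightarrow\mathbf U_I\longrightarrow1
\]
with $C$ independent of $I$. The homomorphisms $\rho$ and $\rho_\lambda$ extend to the completions, and $\rho|_C\neq0$ by the first assertion. This restriction is invariant under conjugation by every $\widehat\Delta_{\{\lambda\}}$, hence by $\widehat\Delta_\Sigma$. Dividing by its kernel, we obtain a central extension $\mathcal E$ of $\mathbf U_\Sigma$ by $\FF_\ell$.

The kernel of $\rho$ splits $\mathcal E$ over $\mathbf U$, the kernel of $\rho_\lambda$ splits it over $\SL_2(k_\lambda)$, and the two splittings agree on $\mathbf U_\lambda$. As $\SL_2(k_\lambda)$ is perfect, its preimage in $\mathcal E$ commutes with the preimage of its centraliser. The splittings therefore multiply to a splitting of $\mathcal E$. The resulting retraction $\mathcal E\to\FF_\ell$ extends $\rho$ to $\Delta_\Sigma$. By~\eqref{CSP}, $\rho$ vanishes on a congruence subgroup, which we have excluded.
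\end{proof}

\subsection{Derived classes}\label{ss:derived}
Fix a type $\theta$, a large $n$ and a prime $\lambda\in\Sigma$. Let $h_\lambda\in G(k_\lambda)$ move the vertex fixed by $U_\lambda$ to a neighbour. The group $T(k_\lambda)$ acts transitively on these neighbours, through a cyclic quotient $\langle\sigma\rangle$ of order $N\lambda+1$. By Lemma~\ref{lem:G}-\textit{i}), this quotient is the Galois group of an extension $R'_n/R_n$ which is abelian over $F$, totally ramified above $\lambda$ and unramified elsewhere. Put $L=R_n(\mu_\ell)$ and $L'=R_n'(\mu_\ell)$. The prime $\lambda\OO_F$ splits completely in $L$.

Let $\sum a_i[g_i]\in\ZZ[G(\Ad^\lambda)/U^\lambda]$ be invariant under $T_\theta V_n$, and suppose that $D=\sum a_iP(g_i)$ has degree zero. Put $D'=\sum a_iP(g_ih_\lambda)$. By \ref{Y1}, the divisors $D$ and $D'$ are rational over $R_n$ and $R'_n$ respectively, and $\sum_{j=0}^{N\lambda}\sigma^jD'=\HH_\lambda D$.

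\begin{proposition}\label{prop:derived}
There exists $\kappa\in H^1(L,M)$ such that
\begin{enumerate}
\item the restriction of $\kappa$ to $L'$ is $\sum_{j=0}^{N\lambda}j\,c(\sigma^jD')$;
\item for every prime $\fL$ above $\lambda$ and every lift $\tilde\sigma$ of $\sigma$ to the inertia group at $\fL$, we have $\kappa(\tilde\sigma)=\pm c(D)(\Frob_\fL)$, with a sign independent of $\fL$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $q=N\lambda$ and $\partial=\sum j\sigma^j$, so that $(\sigma-1)\partial=q+1-\sum\sigma^j$. Since $\HH_\lambda u=0$, we have $\HH_\lambda Z=\dv b$ for a function $b$ on $Y_{k'}$. Therefore
\[
\mathrm N_{L'/L}f(D')=f(\HH_\lambda D)=b(D)^\ell .
\]
The element $\beta=f(D')^{(q+1)/\ell}/b(D)$ has norm $1$, so $\beta=y^{\sigma-1}$ for some $y\in L'^\times$ by Hilbert's Theorem~90. As $f(D')^{\partial(\sigma-1)}=\beta^\ell$, the element $\kappa=f(D')^\partial y^{-\ell}$ lies in $L^\times$. Its class satisfies \textit{i}). Since $f(D')$ is a unit above $\lambda$, the Kummer cocycle of $\kappa$ satisfies $\kappa(\tilde\sigma)\equiv\beta^{-1}\pmod\fL$.

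It remains to compute $\beta$ in the residue field $\FF_{q^2}$. Denote reductions by a bar, and put $a=\bar f(\Fr_*\bar D)$. Supersingular points are fixed by $\Fr^2$, so \ref{Y2} shows that $D'$ reduces to $\Fr_*\bar D$. Thus $f(D')\equiv a$.

The divisor $\bar Z$ is rational over $\FF_{q^2}$, so $\Fr^*\bar Z=q\,\Fr_*\bar Z$ and $\dv\bar b=(q+1)\Fr_*\bar Z$. It follows that $\bar b^{\,q}$ and $(\bar f\circ\Fr)^{(q+1)/\ell}$ have the same divisor. Hence $b(D)\equiv a^{q(q+1)/\ell}$, and
\[
\beta\equiv a^{-(q^2-1)/\ell}.
\]
The Frobenius at $\lambda$ acts on $u$ by a sign $e$, equal to $1$ if $M^*=\ZZ/\ell$ and to $-1$ otherwise. So $\Fr^*\bar Z$ is linearly equivalent to $-e\bar Z$, and $\bar f\circ\Fr=\bar f^{-e}$ up to an $\ell$th power and a locally constant factor. We conclude that $\beta\equiv\bar f(\bar D)^{e(q^2-1)/\ell}$, which is \textit{ii}) by~\eqref{eq:fD}.
\end{proof}

\section{Class groups along anticyclotomic and fake $\ZZ_p$-extensions}

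\subsection{A vanishing theorem}
For a character $\chi$ of type $\theta$ and level $n$, let
\[
\Sel(\chi)\subseteq H^1(F,M^*\otimes\chi^{-1})
\]
consist of the classes whose restriction to $H^1(R_n,M^*)\otimes E$ is finite at all primes not above $S\cup\{\fp\}$.

\begin{theorem}\label{thm:selmer}
We have $\Sel(\chi)=0$ for all but finitely many $\chi$.
\end{theorem}

\begin{proof}
We may fix the type $\theta$.

\emph{Step 1: choice of the divisors.} By Proposition~\ref{prop:good}, there is $\lambda_0\in\Sigma$ with $\varphi_{\lambda_0}\neq0$ in $\cA_{\lambda_0}/\cN_{\lambda_0}$. Lemma~\ref{lem:noinv} allows us to apply Lemma~\ref{lem:local}-\textit{i}) at each prime of $S$ in turn, and then Lemma~\ref{lem:local}-\textit{ii}) with $\pi=\pi_w$ at each $w\neq\fp$ ramified in $F$. We obtain $\xi=\bigotimes_{w\in S}\xi_w$ such that $(\xi\varphi_{\lambda_0})^\theta\neq0$. Put
\[
D(g)=\sum_y\xi(y)\,P(gy)\quad\text{for }g\in G(\Ad),\qquad\psi_w=\xi\varphi_w\quad\text{for }w\in\{\lambda_0\}\cup R .
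\]
The divisors $D(g)$ have degree zero, since the $\xi_w$ have average zero over unipotent subgroups. By Lemma~\ref{lem:phi},
\begin{equation}\label{eq:psi}
\loc_wc(D(g))=\psi_w(g)\qquad\text{for all }g\in G(\Ad^w).
\end{equation}
These values determine $\psi_w$, by weak approximation. Together with~\eqref{eq:hecke}, this shows that $\psi_w$ is admissible.

We discard finitely many characters, so that $n$ is large, $\chi^2\neq1$, and the vanishing in Lemma~\ref{lem:G}-\textit{iii}) holds. By Proposition~\ref{prop:toric} we may also assume that $\Theta(\psi_{\lambda_0},\chi)\neq0$ and, when $R=\{v\}$, that
\begin{equation}\label{eq:dichotomy}
\text{either}\quad\psi_v^\theta=0\quad\text{or}\quad\Theta(\psi_v,\chi)\neq0 .
\end{equation}
Let $L=R_n(\mu_\ell)$ and $D=D(g_n)$. For $x\in H^1(L,M)$, write $x_\chi=\sum_{\tau\in\Gal(L/F)}\chi(\tau)\,\tau x$. By \ref{Y1} and~\eqref{eq:psi}, the class $z=c(D)_\chi$ satisfies
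\begin{equation}\label{eq:z}
\loc_wz=[L:R_n]\,\Theta(\psi_w,\chi)\qquad\text{for }w\in\{\lambda_0\}\cup R .
\end{equation}
In particular, $z\neq0$.

\emph{Step 2: choice of the auxiliary prime.} Suppose that $s\in\Sel(\chi)$ is non-zero. A non-trivial character of an abelian group has no cohomology, so the restriction of $s$ to $L$ is non-zero. We still call it $s$. It satisfies $\tau s=\chi(\tau)s$, and it is locally trivial above $S\cup\{\fp\}$.

View $z$ and $s$ as homomorphisms $\Gal(\bar k/L)\to E$, and let $\iota$ be a complex conjugation. The homomorphisms $g\mapsto z(g)$ and $g\mapsto z(\iota g\iota)$ are eigenvectors of $\Gal(L/F)$ for two characters whose ratio is $\chi^{\pm2}\neq1$. So their sum $g\mapsto z((\iota g)^2)$ is a non-zero homomorphism, and the same holds for $s$. As a group is not the union of two proper subgroups, both are non-zero at some $g$. Chebotarev's theorem, applied to $\iota g$, provides $\lambda\in\Sigma$ and a prime $\fL$ of $L$ above it with
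\[
z(\Frob_\fL)\neq0\qquad\text{and}\qquad s(\Frob_\fL)\neq0 .
\]
Let $\kappa$ be the class attached to $D$ and $\lambda$ in Proposition~\ref{prop:derived}. Since $L'/F$ is abelian, part \textit{ii}) of that proposition gives $\kappa_\chi(\tilde\sigma)=\pm z(\Frob_\fL)$ at $\fL$. So $\kappa_\chi$ is ramified at $\fL$, while $s$ is unramified and non-trivial there. Their local pairing satisfies
\begin{equation}\label{eq:nonzero}
\langle\kappa_\chi,s\rangle_\fL\neq0 .
\end{equation}

\emph{Step 3: reciprocity.} Let $w\in\{\lambda\}\cup R$, and let $\mathfrak w$ be $\fL$ or the fixed prime above $v$. The local degree $d_w$ of $L/F$ at $\mathfrak w$ divides $\ell-1$. For every $x\in H^1(L,M)$, the relation $\tau s=\chi(\tau)s$ gives
\begin{equation}\label{eq:orbit}
\sum_{\mathfrak w'\mid w}\langle x,s\rangle_{\mathfrak w'}=d_w^{-1}\,\langle x_\chi,s\rangle_{\mathfrak w}.
\end{equation}
By Lemma~\ref{lem:finite} and Proposition~\ref{prop:derived}-\textit{i}), $\kappa$ is finite above all good primes other than $\lambda$. Hence its pairing with $s$ vanishes at all primes not above $\{\lambda\}\cup R$. If $R=\emptyset$, the global reciprocity law and~\eqref{eq:orbit} already contradict~\eqref{eq:nonzero}.

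If $R=\{v\}$, we reach the same contradiction once we show that $\langle\kappa_\chi,s\rangle_{\mathfrak w}=0$ for $\mathfrak w\mid v$. We use~\eqref{eq:dichotomy}. Suppose first that $\psi_v^\theta=0$. Then Proposition~\ref{prop:derived}-\textit{i}) and~\eqref{eq:psi} give
\[
\loc_v\kappa_\chi=[L:R_n]\sum_{j}\,\sum_{t}j\,\chi(t)\,\psi_v^\theta(t\sigma^jg_nh_\lambda)=0 ,
\]
where $t$ runs through representatives of $\GG_n/\Phi$. So $\kappa_\chi$ and $s$ are both unramified at $\mathfrak w$, and they pair to zero. Suppose next that $\Theta(\psi_v,\chi)\neq0$. Then $z$ is ramified at $\mathfrak w$, by~\eqref{eq:z}. The reciprocity law for $c(D)$ and $s$ only involves the primes above $v$, and it yields $\langle z,s\rangle_{\mathfrak w}=0$. So the unramified class $s$ is trivial at $\mathfrak w$, and again the pairing vanishes.
\end{proof}

\begin{theorem}\label{thm:rational}
The point $u$ is rational over $k$. Thus $J(k)$ contains a point of order $\ell$ whose associated covering is not a congruence covering.
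\end{theorem}

\begin{proof}
Otherwise $M^*=\mu_\ell$. Let $\chi$ be a non-trivial character of $p$-power order, and let $F_\chi/F$ be the cyclic extension that it cuts out. By Dirichlet's theorem,
\[
(\OO_{F_\chi}^\times\otimes\QQ)\oplus\QQ\cong\QQ[\Gal(F_\chi/F)]^{d}.
\]
Since $\ell\neq p$, the $\chi$-eigenspace of $\OO_{F_\chi}^\times\otimes E$ has dimension at least $d$, and Kummer theory embeds it into $\Sel(\chi)$. There are infinitely many such $\chi$, which contradicts Theorem~\ref{thm:selmer}. The last assertion is part of Proposition~\ref{prop:good}.
\end{proof}

\subsection{Stabilisation of class groups}
We now know that $M^*=\ZZ/\ell$. Theorem~\ref{thm:selmer} therefore implies that
\begin{equation}\label{eq:final}
\parbox{0.8\textwidth}{for all but finitely many $\chi$, no non-zero class in $H^1(F,\chi^{-1})$ is unramified outside $\ff\fp$.}
\end{equation}

\begin{theorem}\label{thm:main}
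Assume \eqref{H}, and let $\ff$ be an ideal prime to $\ell\fp$ whose prime divisors split in $F$. Then extension of ideals is an isomorphism $A_{F[\ff\fp^{n-1}]}\to A_{F[\ff\fp^n]}$ for all $n\gg0$.
\end{theorem}

\begin{proof}
Write $F_n=F[\ff\fp^n]$. For $n\gg0$ the extension $F_n/F_{n-1}$ has degree $p$, so $A_{F_n}=A_{F_{n-1}}\oplus A'$, where $A'$ is the kernel of the norm. Suppose that $A'\neq0$. The abelian group $\Gal(F_n/F)$ then has an eigenvector in $\Hom(A',E)$, and its character $\chi$ is non-trivial on $\Gal(F_n/F_{n-1})$.

By class field theory, this eigenvector is an everywhere unramified element of $H^1(F_n,\chi^{-1})^{\Gal(F_n/F)}$. Since $\chi\neq1$, the inflation-restriction sequence shows that it comes from a non-zero class in $H^1(F,\chi^{-1})$. That class is unramified outside $\ff\fp$, because $F_n/F$ is. Distinct values of $n$ give distinct characters, so by~\eqref{eq:final} this happens for only finitely many $n$.
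\end{proof}

\subsection{Two consequences}

\begin{corollary}\label{cor:fake}
Assume \eqref{H}. Let $L_\infty=\bigcup L_n$ be the $\ZZ_p$-extension of $F$ contained in $F[\fp^\infty]$, and let $K_n\subseteq L_n$ be the subfields fixed by an involution of $\Gal(L_\infty/k)$. Then $|A_{L_n}|$ and $|A_{K_n}|$ are constant for $n\gg0$.
\end{corollary}

\begin{proof}
Each $L_n$ has bounded index in some $F[\fp^m]$. The class number of a field divides the class number of a finite extension multiplied by the degree. So $|A_{L_n}|$ and $|A_{K_n}|$ are bounded, by Theorem~\ref{thm:main}. Both sequences are non-decreasing, because consecutive layers have relative degree $p$.
\end{proof}

\begin{corollary}\label{cor:iwasawa}
In the setting of Theorem~\ref{thm:main}, suppose that all primes above $\ell$ split in $F/k$. Let $X_n$ be the Galois group of the maximal unramified abelian pro-$\ell$ extension of the cyclotomic $\ZZ_\ell$-extension of $F[\ff\fp^n]$. Then $X_n\to X_{n-1}$ is an isomorphism for $n\gg0$. In particular, the $\ell$-adic Iwasawa invariants $\lambda$ and $\mu$ of $F[\ff\fp^n]$ are eventually constant.
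\end{corollary}

\begin{proof}
The map is a split surjection for $n\gg0$. As in the proof of Theorem~\ref{thm:main}, a non-zero kernel gives a character $\chi$ of level $n$ and a non-zero class $s\in H^1(F,\chi^{-1})$ which becomes unramified in the cyclotomic $\ZZ_\ell$-extension of $F[\ff\fp^n]$. This class is unramified outside $\ff\fp\ell$.

At a prime above $\ell$, the restriction of $s$ to inertia is Frobenius equivariant. It factors through the inertia group of an abelian extension of $F$, on which Frobenius acts trivially. But $\chi(\Frob)\neq1$ for $n\gg0$, by Lemma~\ref{lem:G}-\textit{iii}). So $s$ is unramified above $\ell$, and we conclude by~\eqref{eq:final}.
\end{proof}

\begin{remark}\label{rmk:limits}
Some condition on $\ff$ is necessary. Inert primes other than $\fp$ split completely in $L_\infty/F$. If $\ff$ is divisible by enough of them with norm congruent to $-1$ modulo $\ell$, genus theory makes the $\ell$-rank of the class groups grow at least like $p^n$, as in the examples of~\cite{Was75}.

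The other two hypotheses come from the method, and we do not know how to remove them. The condition $k_\fp=\QQ_p$ ensures that the trace in Proposition~\ref{prop:toric} leaves a sum of bounded length. The essential use of~\eqref{H} is in Lemma~\ref{lem:finite}, where it distinguishes $\mu_\ell$ from $\ZZ/\ell$ at the primes above $\ell$.
\end{remark}

\end{document}
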